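\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CX}{\mathcal X}
\newcommand{\fd}{\mathfrak d}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Hyperbolicity of the Hodge class]
{Hyperbolicity of the Hodge class of Calabi-Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
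In this paper, we prove that the Weil-Petersson form of any polarized family
of Calabi-Yau manifolds satisfies a sharp linear isoperimetric inequality,
and has a primitive on the universal cover of the base which is bounded by
the sup norm of the Kodaira-Spencer form. This is the Calabi-Yau counterpart
of McMullen's theorem for Riemann surfaces. It implies that a projective
manifold mapping finitely to the moduli stack is K\"ahler hyperbolic. The
proof uses the absolute grading of Floer homology in place of Hodge theory,
and so applies to \emph{symplectic} fibrations with Calabi-Yau fibers. For
these it gives an inequality of Arakelov type, and the vanishing of the Hodge
class when the monodromy is amenable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin with a theorem of McMullen on the Teichm\"uller space of a Riemann
surface, whose Calabi-Yau counterpart is the subject of this paper.

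\subsection{Weil-Petersson forms and McMullen's theorem}

Following Gromov \cite{gromov}, a compact complex manifold is called
\emph{K\"ahler hyperbolic} if it carries a K\"ahler form whose lift to the
universal cover is the differential of a bounded one-form.

\begin{thm}[McMullen \cite{mcmullen}]
The Weil-Petersson form on the Teichm\"uller space of a closed Riemann surface
of genus at least two has a primitive that is bounded with respect to the
Teichm\"uller metric.
\end{thm}

In particular the base of a compact effective family of curves is K\"ahler
hyperbolic. It is natural to ask whether the same holds for families of
polarized Calabi-Yau manifolds. Here the Weil-Petersson form $\omega_{WP}$ is
the curvature of the Hodge line bundle $\CH$ of holomorphic volume forms
\cite{tian,todorov}.

For abelian varieties and for hyperk\"ahler manifolds the answer is yes,
because $\omega_{WP}$ is pulled back from a bounded symmetric domain. This
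argument breaks down for Calabi-Yau threefolds. Their period domain contains
compact curves on which $\CH$ has non-zero degree, so the curvature of $\CH$ is
not even exact there. Hodge theory does give several related results. Among
them are the Arakelov inequality $\deg \CH \leq n(g-1)$ for a smooth family of
$n$-folds over a closed curve of genus $g\geq 1$ (see \cite{VZ}), and
Eyssidieux's extension of Gromov's $L^2$-methods to variations of Hodge
structure \cite{eyssidieux}. Boundedness of lifted period maps is also claimed
in the preprint \cite{liu-shen}, of which we make no use. We know of no earlier
estimate for a primitive of $\omega_{WP}$ in general.

There is a second, symplectic, side to the question. The first Chern class of
$\CH$ makes sense for a bundle of symplectic manifolds, and one may ask how
much of its rigidity survives in that setting. Two cases were understood.
Over the two-sphere the class vanishes, as a consequence of Seidel's work
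\cite{seidel:pi1}. For \emph{flat} bundles one gets a Milnor-Wood inequality by
averaging the Maslov cocycle over the fiber, as in Barge-Ghys \cite{BG} and
Entov \cite{entov}. Neither argument applies to a general bundle over the
two-torus.

\subsection{Calabi-Yau fibrations}

All manifolds are smooth, and the base $B$ is connected. If the vertical
tangent bundle $T^vE$ of a fiber bundle is a symplectic vector bundle, we write
$K = \det_\C (T^vE)^*$ for its canonical line bundle.

\begin{defn}\label{defn:CY}
A \emph{Calabi-Yau fibration} consists of a fiber bundle $\pi: E \to B$ with
closed connected fiber $M$ of dimension $2n$, and a two-form $\Omega$ on $E$,
such that
\begin{enumerate}
\item $\Omega$ is closed and is nondegenerate on each fiber,
\item $c_1(K) = \pi^*\lambda$ in $H^2(E;\R)$ for some $\lambda \in H^2(B;\R)$.
\end{enumerate}
We call $\lambda$ the \emph{Hodge class}.
\end{defn}

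If $b_1(M) = 0$ and $c_1(M)$ is torsion, then \emph{every} bundle with
structure group $\Symp(M,\omega)$ is of this form (Lemma \ref{lem:automatic}).
No complex structure is required on $M$, and the monodromy need not come from
algebraic geometry. We refer to \cite{KSW} for the relation between algebraic
and symplectic monodromy.

We attach a regular covering $\widehat B \to B$ to the fibration. When
$b_1(M) = 0$, it is the covering given by the kernel of the monodromy
$\pi_1(B) \to \pi_0\Symp(M)$. When $b_1(M) > 0$, it is the universal covering.
We denote its deck group by $\Gamma$.

Choose a compatible complex structure $J$ on $T^vE$, a closed form $\eta$
representing $\lambda$, and a unitary connection $\nabla$ on $K$ with Chern
form $\pi^*\eta$. In section \ref{sec:phase} we associate to these data a
seminorm $\|\cdot\|$ on $TB$, the \emph{phase norm}. It is the largest rate at
which symplectic parallel transport turns the phase of a Lagrangian plane. We
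write $\ell(\gamma) = \int \|\dot\gamma\|\,dt$ for the corresponding length.

\subsection{Statement of the main results and the curvature issue}

Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $\pi: E \to B$ be a Calabi-Yau fibration.
\begin{enumerate}
\item Every smooth map $u: D^2 \to B$ satisfies
$$
\Big|\int_{D^2} u^*\eta\Big| \leq \ell(u|_{\del D^2}).
$$
\item For any Riemannian metric $|\cdot|$ on $B$ and any $\e > 0$, the lift of
$\eta$ to $\widehat B$ has a smooth primitive $\theta$ with
$|\theta(v)| \leq \|v\| + \e|v|$ for all $v \in T\widehat B$.
\end{enumerate}
\end{thm}

By a \emph{polarized Calabi-Yau family} we mean a proper holomorphic submersion
$f:\CX \to B$, whose fibers are connected with trivial canonical bundle,
together with a closed real $(1,1)$-form on $\CX$ that is positive on the
fibers. Each fiber then has a Ricci-flat metric. Each $v \in T_bB$ has a
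Beltrami form $\mu_v$, the harmonic representative of its Kodaira-Spencer
class. We put
$$
\|v\|_\infty = \max_{x \in f^{-1}(b)} \tr|\mu_v(x)|,
$$
where $\tr|\cdot|$ is the sum of the $n$ singular values. We normalize
$\omega_{WP}$ to be $2\pi$ times the Chern form of $\CH = f_*K_{\CX/B}$.

\begin{thm}\label{thm:WP}
For any polarized Calabi-Yau family and any smooth $u: D^2 \to B$ with boundary
loop $\gamma$, we have
\begin{equation}\label{eq:WP}
\Big|\int_{D^2} u^*\omega_{WP}\Big| \leq \int \|\dot\gamma\|_\infty\, dt.
\end{equation}
For any Riemannian metric on $B$ and any $\e>0$, the lift of $\omega_{WP}$ to
$\widehat B$ has a smooth primitive $\theta$ with
$|\theta(v)| \leq \|v\|_\infty + \e|v|$. In no fiber dimension can the right
hand side of \eqref{eq:WP} be multiplied by a constant less than one.
\end{thm}

\begin{cor}\label{cor:KH}
Let $B$ be a projective manifold of dimension $m$ carrying a polarized
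Calabi-Yau family. Suppose that the Kodaira-Spencer map is injective on the
tangent space at a general point of each positive dimensional subvariety of
$B$. Then $B$ is K\"ahler hyperbolic. In particular
$(-1)^{m-p}\chi(B,\Omega^p_B) > 0$ for $0 \leq p \leq m$.
\end{cor}

The hypothesis holds when the classifying map to the moduli of polarized
manifolds is finite. On the symplectic side we obtain

\begin{cor}\label{cor:arakelov}
Let $\pi: E \to B$ be a Calabi-Yau fibration over a closed manifold.
\begin{enumerate}
\item If $\Gamma$ is amenable, then $\lambda = 0$. This applies to every
Calabi-Yau fibration over a torus.
\item If $B$ is an oriented hyperbolic surface of genus $g$, and $N$ is the mean
value of the phase norm on its unit tangent bundle, then
$$
\Big|\int_B \lambda\Big| \leq 2\pi N\,(2g-2).
$$
\end{enumerate}
\end{cor}

Thus, if $b_1(M)=0$ and $c_1(M)$ is torsion, any two commuting symplectic
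mapping classes of $M$ give an $M$-bundle over $T^2$ whose total space, with
Thurston's symplectic form, again has torsion first Chern class. The underlying
fact about groups is Corollary \ref{cor:shift}: the shift is undistorted in the
graded symplectic mapping class group. The categorical counterpart of this
shift is studied by Fan and Filip \cite{FF}. Our statement needs no assumption
on the Fukaya category of $M$.

We should also say what is not proved. The bound in Corollary
\ref{cor:arakelov} (2) depends on the fibration through $N$. We do not obtain a
Milnor-Wood bound depending only on $n$ and $g$, and we do not know whether one
holds for symplectic fibrations when $g \geq 2$.

The issue to be overcome in the proof is the curvature of the symplectic
connection. The holonomy around the boundary of a disc is a Hamiltonian
diffeomorphism, and the phase it adds at a given point may a priori be as large
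as the area of the disc. Averaging over the fiber does not remove this term. We
use instead a \emph{fixed point} of the holonomy, chosen so that its
contribution has the right sign. Such fixed points exist because the Floer
homology of a Calabi-Yau manifold is $\Z$-graded and is non-zero in its two
extreme degrees.

The phase functions we use are those of graded symplectic geometry
\cite{seidel:graded}. The idea of comparing a Floer-theoretic fixed point with
the length of a word is due to Polterovich \cite{polterovich}, who used the
action on aspherical manifolds. The passage from an isoperimetric inequality to
a bounded primitive goes back to Sullivan \cite{sullivan}; see also
\cite{sikorav}.

\section{Basic facts on the mean index}

This section collects the Floer-theoretic input. For a Lagrangian subspace
$\Lambda = U\R^n$ of $\C^n$ with $U \in U(n)$, write
$\det^2(\Lambda) = (\det U)^2$.

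Let $\Psi:[0,1] \to \Sp(2n,\R)$ be a path with $\Psi(0) = I$, extended to
$[0,\infty)$ by $\Psi(t+1) = \Psi(t)\Psi(1)$. We denote by $\widehat\mu(\Psi)$
its mean index \cite{SZ}, normalized so that the loop $e^{2\pi i t}$ in $U(1)$
has mean index $2$. The Conley-Zehnder index $\mu_{CZ}$ is taken with the same
sign.

\begin{lem}\label{lem:mean}
The mean index has the following properties.
\begin{enumerate}
\item It depends continuously on $\Psi$.
\item If $1$ is not an eigenvalue of $\Psi(1)$, then
$|\mu_{CZ}(\Psi) - \widehat\mu(\Psi)| \leq n$.
\item For any Lagrangian subspace $\Lambda$, let $\alpha$ be a continuous
function with $\det^2(\Psi(t)\Lambda) = e^{2\pi i\alpha(t)}$. Then
$\widehat\mu(\Psi) = \lim_{k\to\infty}\alpha(k)/k$.
\end{enumerate}
\end{lem}

Statements (1) and (2) are in \cite{SZ}. We recall the proof of (3) in the
Appendix.

Now let $(M,\omega)$ be closed with $c_1|_{\pi_2(M)} = 0$, and let $x$ be a
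contractible one-periodic orbit of $H:\R/\Z \times M \to \R$. A disc bounding
$x$ trivializes $x^*TM$, and the linearized flow becomes a path $\Psi$ as
above. By the hypothesis on $c_1$, its indices do not depend on the disc. We
denote them by $\widehat\mu(x)$ and, if $x$ is nondegenerate, by $\mu_{CZ}(x)$.

\begin{thm}[Hofer-Salamon \cite{HS}]\label{thm:HS}
Let $M$ be as above and let $H$ be nondegenerate. There is a chain complex over
a Novikov field, generated by the contractible one-periodic orbits of $H$ and
$\Z$-graded by $\mu_{CZ}$, whose homology in degree $k$ has dimension
$\dim H_{k+n}(M;\Z/2)$.
\end{thm}

\begin{prop}\label{prop:orbits}
Let $M$ be as above. Every Hamiltonian $H$, degenerate or not, has contractible
one-periodic orbits $x_+$ and $x_-$ with
$\widehat\mu(x_+) \geq 0 \geq \widehat\mu(x_-)$.
\end{prop}

\begin{proof}
If $H$ is nondegenerate, Theorem \ref{thm:HS} gives orbits with $\mu_{CZ} = n$
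and with $\mu_{CZ} = -n$, and Lemma \ref{lem:mean} (2) applies. In general,
choose nondegenerate $H_j$ converging to $H$ in $C^\infty$. After passing to a
subsequence, the orbits $x_\pm$ of $H_j$ converge in $C^1$ to orbits of $H$.
The limits are contractible, and the linearized flows converge as well. The
inequalities pass to the limit by Lemma \ref{lem:mean} (1).
\end{proof}

\section{Calabi-Yau fibrations and the phase norm}\label{sec:phase}

We first justify two assertions made in the introduction.

\begin{lem}\label{lem:automatic}
The Hodge class of a Calabi-Yau fibration is unique. If $(M,\omega)$ is closed
and connected, $b_1(M) = 0$ and $c_1(M)$ is torsion, then any bundle with
structure group $\Symp(M,\omega)$ is a Calabi-Yau fibration for a suitable
$\Omega$ extending the fiberwise forms.
\end{lem}

\begin{proof}
Integration along the fiber sends $\pi^*\lambda \cup [\Omega]^n$ to a non-zero
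multiple of $\lambda$, which gives uniqueness. If $b_1(M) = 0$, every
symplectic vector field on $M$ is Hamiltonian. Hence any symplectic connection
has a closed coupling form $\Omega$ (\cite{GLS}, Chapter 6 of \cite{MS}). The
Leray spectral sequence shows that a class in $H^2(E;\R)$ which vanishes on the
fiber comes from $B$, and this applies to $c_1(K)$.
\end{proof}

Fix a Calabi-Yau fibration and the data $J$, $\eta$, $\nabla$. Such a $\nabla$
exists because any closed form representing $c_1(K)$ is the Chern form of some
unitary connection. The $\Omega$-orthogonal complement of $T^vE$ is a
connection on $E$. Since $\Omega$ is closed, its parallel transport is
symplectic.

Let $\CL \to E$ be the bundle of Lagrangian subspaces of $T^vE$. The derivative
of parallel transport carries Lagrangian planes to Lagrangian planes, and so
defines a connection on the bundle $\CL \to B$. We write
$\widetilde v_\Lambda$ for the horizontal lift of $v \in T_bB$ at a point
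$\Lambda$ of the fiber $\CL_b$.

An orthonormal basis of $\Lambda \in \CL$ is a unitary basis of the vertical
tangent space. If $e^1, \dots, e^n$ is the dual complex basis, then
$$
\fd(\Lambda) = (e^1 \wedge \dots \wedge e^n)^{\otimes 2}
$$
depends only on $\Lambda$. This is a unit section of the pull-back of
$K^{\otimes 2}$ to $\CL$. So there is a real one-form $\sigma$ on $\CL$ with
\begin{equation}\label{eq:sigma}
\nabla \fd = 4\pi i\, \sigma \otimes \fd.
\end{equation}

\begin{defn}
The \emph{phase norm} of $v \in T_bB$ is
$$
\|v\| = \max_{\Lambda \in \CL_b} |\sig(\widetilde v_\Lambda)|.
$$
\end{defn}

As $\CL_b$ is compact, this is a continuous function on $TB$, and it is a
seminorm on each tangent space. All these structures are compatible with
pull-back.

Let $S$ be a compact connected oriented surface with $\del S \neq \emptyset$,
and let $u: S \to B$. In a symplectic trivialization $u^*E \cong S \times M$,
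parallel transport along a boundary circle is a symplectic isotopy of $M$. We
call the trivialization \emph{Hamiltonian} if all these isotopies are
Hamiltonian.

\begin{lem}\label{lem:triv}
A Hamiltonian trivialization exists in each of the following cases:
\begin{enumerate}
\item $S$ is a disc;
\item $b_1(M) = 0$ and $u$ lifts to $\widehat B$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Trivialize by parallel transport along the radii, and let $(r,t)$ be polar
coordinates. Then $\Omega(\del_r,\xi) = 0$ for vertical $\xi$. Let $\beta$ be
the restriction of $\Omega(\del_t,\cdot)$ to the fibers, and let
$h = \Omega(\del_r,\del_t)$. The equation $d\Omega(\del_r,\del_t,\xi) = 0$
reads $\del_r\beta = -d_Mh$. Since $\beta$ vanishes at $r = 0$, it is exact on
every fiber. The horizontal lift of $\del_t$ is $\del_t + X$ with
$\iota_X\omega = -\beta$, so $X$ is Hamiltonian.

(2) The surface $S$ is homotopy equivalent to a graph, and the monodromy of
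$u^*E$ in $\pi_0\Symp(M)$ is trivial. So $u^*E$ is a trivial symplectic bundle.
Any trivialization is Hamiltonian because $b_1(M) = 0$.
\end{proof}

\section{Isoperimetric inequality for the Hodge form}

The following proposition is the main step. Together with Lemma \ref{lem:triv}
(1), it proves Theorem \ref{thm:main} (1).

\begin{prop}\label{prop:iso}
Suppose that $u^*E$ has a Hamiltonian trivialization, and let
$\gamma_1, \dots, \gamma_r$ be the boundary loops of $u: S \to B$. Then
$$
\Big|\int_S u^*\eta\Big| \leq \sum_{j=1}^r \ell(\gamma_j).
$$
\end{prop}

\begin{proof}
Identify $u^*E$ with $S \times M$, and parametrize each oriented boundary
circle $\del_jS$ by $\R/\Z$. Parallel transport along $\del_jS$ is the flow of
a one-periodic Hamiltonian $H_j$. Let $x_j$ be any contractible one-periodic
orbit of $H_j$. We claim that
\begin{equation}\label{eq:key}
\Big|\int_S u^*\eta + \frac12\sum_j \widehat\mu(x_j)\Big|
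\leq \sum_j \ell(\gamma_j).
\end{equation}

Choose $w: S \to M$ as follows. It is constant outside a collar of $\del S$,
and on the collar of $\del_jS$ it factors through a disc bounding $x_j$. This
is possible since $M$ is connected. Then $s(z) = (z,w(z))$ is a section of
$u^*E$ which is horizontal along $\del S$. We trivialize the symplectic bundle
$s^*T^vE = w^*TM$ over the discs, using the same frame at their centers, and
extend by that frame to the rest of $S$. After a homotopy this trivialization
is unitary with respect to $J$. Over $\del_jS$ it is homotopic to the one that
defines $\widehat\mu(x_j)$.

In this trivialization $s^*K$ has the unit section
$dz = dz_1 \wedge \dots \wedge dz_n$. Write
$$
\nabla dz = -2\pi i\, a \otimes dz, \qquad a \in \Omega^1(S).
$$
The Chern form of $s^*K$ is $da$. Since the Chern form of $K$ is pulled back
from the base, we get $da = u^*\eta$. Hence
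\begin{equation}\label{eq:stokes}
\int_S u^*\eta = \sum_j \int_{\del_jS} a.
\end{equation}

Fix $j$, and let $\Psi$ be the linearized flow of $H_j$ along $x_j$. For a
Lagrangian subspace $\Lambda \subset \C^n$, the planes
$\Lambda_t = \Psi(t)\Lambda$ with $0 \leq t \leq k$ form a horizontal path in
$\CL$. It lies over the loop $\gamma_j$ traversed $k$ times. Write
$\det^2(\Lambda_t) = e^{2\pi i\alpha(t)}$. Then
$\fd(\Lambda_t) = e^{-2\pi i\alpha(t)}(dz)^{\otimes 2}$, and \eqref{eq:sigma}
gives
$$
\sigma(\dot\Lambda_t) = -\tfrac12\dot\alpha(t) - a(\del_t).
$$
The left hand side has absolute value at most $\|\dot\gamma_j(t)\|$. We
integrate over $[0,k]$, divide by $k$ and let $k \to \infty$. By Lemma
\ref{lem:mean} (3) the result is
$$
\Big|\frac12\widehat\mu(x_j) + \int_{\del_jS} a\Big| \leq \ell(\gamma_j).
$$
Summing over $j$ and using \eqref{eq:stokes} proves \eqref{eq:key}.

Condition (2) of Definition \ref{defn:CY} implies $c_1|_{\pi_2(M)} = 0$, so
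Proposition \ref{prop:orbits} applies to each $H_j$. If we take all $x_j$ with
$\widehat\mu(x_j) \geq 0$, then \eqref{eq:key} gives
$\int_S u^*\eta \leq \sum_j \ell(\gamma_j)$. If we take all $x_j$ with
$\widehat\mu(x_j) \leq 0$, it gives
$\int_S u^*\eta \geq -\sum_j \ell(\gamma_j)$.
\end{proof}

\begin{exm}
The closed form $\Omega$ cannot be dispensed with. The twistor family of a K3
surface is a holomorphic submersion over $\C P^1$, with a K\"ahler form on each
fiber, whose Hodge bundle has degree $-2$. On the other hand, Proposition
\ref{prop:iso} applied to the complement of a shrinking disc shows that the
Hodge class of a Calabi-Yau fibration over a sphere is zero.
\end{exm}

\section{Construction of the bounded primitive}

In this section we prove Theorem \ref{thm:main} (2). We work on $\widehat B$,
and use the same letters for the lifts of $\eta$ and of the two norms. A
piecewise smooth path can be reparametrized to be smooth without changing its
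length or any line integral, so we do not distinguish between the two.

\begin{lem}\label{lem:loops}
There is a smooth one-form $a$ on $\widehat B$ with $da = \eta$ and
$\int_\gamma a \leq \ell(\gamma)$ for every loop $\gamma$ in $\widehat B$.
\end{lem}

\begin{proof}
Suppose first that $b_1(M) > 0$, so that $\widehat B$ is simply connected.
Given a sphere in $\widehat B$, apply Proposition \ref{prop:iso} to the
complement of a small disc and let that disc shrink. This shows that $\eta$
vanishes on $\pi_2(\widehat B) = H_2(\widehat B;\Z)$, so $\eta$ has a primitive
$a$. Every loop bounds a disc, and the inequality is Theorem \ref{thm:main}
(1).

Now suppose that $b_1(M) = 0$. By Lemma \ref{lem:triv} (2), Proposition
\ref{prop:iso} applies to all surfaces with boundary in $\widehat B$. As
before, $\eta$ integrates to zero over every closed surface, and so has a
primitive $a_0$. Consider finite sums $z = \sum c_j\gamma_j$ of loops with real
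coefficients $c_j \geq 0$, and put $\ell(z) = \sum c_j\ell(\gamma_j)$. We claim
that
\begin{equation}\label{eq:cycles}
\int_z a_0 \leq \ell(z) \quad\text{whenever } [z] = 0
\text{ in } H_1(\widehat B;\R).
\end{equation}
If the $c_j$ are rational, some positive multiple of $z$ is the boundary of a
connected surface, and \eqref{eq:cycles} follows from Stokes' formula and
Proposition \ref{prop:iso}. For fixed loops $\gamma_j$, the admissible vectors
$(c_j)$ form a rational polyhedral cone. Rational points are dense in it, and
the claim follows.

For $c \in H_1(\widehat B;\R)$ define
$$
p(c) = \inf\Big\{\ell(z) - \int_z a_0 \;\Big|\; [z] = c\Big\}.
$$
Adding to $z$ a fixed cycle in the class $-c$ and using \eqref{eq:cycles}, we
see that $p(c)$ is finite and that $p(0) = 0$. The function $p$ is subadditive
and positively homogeneous. By the Hahn-Banach theorem it dominates a linear
functional, which is given by integration of a closed one-form $a_1$. Then
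$a = a_0 + a_1$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Take $a$ as in Lemma \ref{lem:loops}, fix $b_0 \in \widehat B$, and define
$$
F_0(b) = \sup\Big\{\int_\gamma a - \ell(\gamma) \;\Big|\;
\gamma \text{ is a path from $b_0$ to $b$}\Big\}.
$$
Closing up $\gamma$ by a fixed path from $b$ to $b_0$ shows that $F_0(b)$ is
finite. For any path $\delta$ from $b$ to $b'$, concatenation with $\delta$ and
with its reverse gives
$$
\Big|F_0(b') - F_0(b) - \int_\delta a\Big| \leq \ell(\delta).
$$
So $F_0$ is locally Lipschitz, and $|(a - dF_0)(v)| \leq \|v\|$ at every point
where $F_0$ is differentiable.

It remains to smooth $F_0$. Let $\{\chi_i\}_{i \geq 1}$ be a locally finite
partition of unity, with each $\chi_i$ compactly supported in a coordinate
chart. Let $F_i$ be a mollification of $F_0$ in the $i$-th chart. Then $dF_i$
is an average of nearby values of $dF_0$. Since $a$ and $\|\cdot\|$ are
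continuous, a sufficiently fine mollification satisfies
$$
|(a - dF_i)(v)| \leq \|v\| + \tfrac{\e}{2}|v|, \qquad
|F_i - F_0|\,|d\chi_i| \leq 2^{-i-1}\e
$$
on the support of $\chi_i$. Put $F = \sum\chi_iF_i$. Then
$$
a - dF = \sum_i \chi_i\,(a - dF_i) - \sum_i (F_i - F_0)\,d\chi_i,
$$
and so $\theta = a - dF$ satisfies the required bound.
\end{proof}

\section{Families of Ricci-flat K\"ahler manifolds}

To deduce Theorem \ref{thm:WP} we have to compute the phase norm of a polarized
Calabi-Yau family $f:\CX \to B$. Let $\Omega_0$ be the given $(1,1)$-form. By
Yau's theorem \cite{yau} and the implicit function theorem, there is a smooth
function $\phi$ on $\CX$ such that
$$
\Omega = \Omega_0 + i\del\overline\del\phi
$$
is a Ricci-flat K\"ahler form on each fiber. We take $J$ to be the complex
structure and $\nabla$ to be the Chern connection of $K = K_{\CX/B}$ for the
fiberwise metric.

A holomorphic volume form on a fiber has constant pointwise norm, and the
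volume of the fibers is constant. So $K = f^*\CH$ as Hermitian holomorphic line
bundles, where $\CH$ carries a constant multiple of the $L^2$-metric. Thus
$(\CX,\Omega)$ is a Calabi-Yau fibration with $\eta = \omega_{WP}/2\pi$.

Let $b(t)$ be a path in $B$ with $\dot b(0) = v$, and let
$P_t: X_{b(0)} \to X_{b(t)}$ be the symplectic parallel transport. We write
$\dot J$ for the derivative of $P_t^*J$ at $t = 0$, and put
$$
\mu_v = -\tfrac12 J\dot J.
$$
This is a complex antilinear, self-adjoint endomorphism of $TX_{b(0)}$, and it
is the Beltrami form of the deformation. It is the harmonic representative of
the Kodaira-Spencer class, and $\omega_{WP}$ is a positive multiple of the
$L^2$-product of these representatives \cite{tian,todorov,FS}.

\begin{prop}\label{prop:kahler}
The phase norm of a polarized Calabi-Yau family is
$\|v\| = \|v\|_\infty/2\pi$.
\end{prop}

\begin{proof}
For a local section $s$ of $K$, let $D_vs$ be the $(n,0)$-part of
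$\frac{d}{dt}P_t^*s$ at $t = 0$. We first check that $D$ agrees with $\nabla$
in the horizontal directions. The horizontal distribution is $J$-invariant,
because $\Omega$ has type $(1,1)$. A holomorphic section $s$ is locally the
restriction of a holomorphic $n$-form on $\CX$, whose Lie derivative along any
$(0,1)$-vector field vanishes. So the $(0,1)$-part of $D$ is $\overline\del$.
Next, $s \wedge \overline s$ is a constant multiple of $|s|^2\Omega^n$ on the
fibers, and $P_t$ preserves the fiberwise form $\Omega^n$. Differentiating this
identity shows that $D$ is compatible with the metric. These two properties
characterize the Chern connection.

Let $s_t$ be a parallel unit section of $\CH$ along $b(t)$. Write $s = s_0$,
and let $\dot s$ be the derivative of $P_t^*s_t$ at $t = 0$. By the previous
paragraph, $\dot s$ has no $(n,0)$-part. The form $P_t^*s_t$ is complex
multilinear with respect to $P_t^*J$. Differentiating this condition gives
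$$
\dot s(Je_1,e_2,\dots,e_n) + s(\dot Je_1,e_2,\dots,e_n)
= i\,\dot s(e_1,\dots,e_n),
$$
which determines $\dot s$ up to a form of type $(n,0)$. Since
$\dot J = 2J\mu_v$, the solution with no $(n,0)$-part is
\begin{equation}\label{eq:sdot}
\dot s(e_1,\dots,e_n) = \sum_j s(e_1,\dots,\mu_ve_j,\dots,e_n).
\end{equation}

Now let $e_1,\dots,e_n$ be an orthonormal basis of a Lagrangian plane $\Lambda$
at $x$. Write $\mu_ve_j = \sum_k \mu_{kj}e_k$ with $\mu_{kj} \in \C$, and put
$\vartheta(t) = \arg\,(P_t^*s_t)(e_1,\dots,e_n)$. Then
$\fd(DP_t\Lambda) = e^{-2i\vartheta(t)}s_t^{\otimes 2}$. From \eqref{eq:sigma}
and \eqref{eq:sdot} we obtain
$$
\sigma(\widetilde v_\Lambda) = -\frac{\dot\vartheta(0)}{2\pi}
= -\frac{1}{2\pi}\operatorname{Im}\sum_j \mu_{jj}.
$$
Its absolute value is at most $\tr|\mu_v(x)|/2\pi$. To see that this bound is
attained, choose a unitary basis $f_j$ with $\mu_vf_j = m_jf_j$ and
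$m_j \geq 0$. Then $e_j = e^{-i\pi/4}f_j$ spans a Lagrangian plane, and
$\mu_ve_j = im_je_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WP}]
The inequality and the primitive follow from Theorem \ref{thm:main} and
Proposition \ref{prop:kahler}. For sharpness, consider the family
$(\C/(\Z + \tau\Z))^n$ over the upper half plane, with $y=\operatorname{Im}\tau$.
A holomorphic frame of $\CH$ has squared norm $y^n$, and each factor has
Beltrami form of size $|\dot\tau|/2y$. So $\omega_{WP}$ is $n/2$ times the
hyperbolic area form, and $\|\cdot\|_\infty$ is $n/2$ times the hyperbolic
norm. The ratio of the two sides of \eqref{eq:WP} tends to one for large round
discs.
\end{proof}

\section{Proofs of the corollaries}

\subsection{K\"ahler hyperbolicity}

\begin{proof}[Proof of Corollary \ref{cor:KH}]
The form $\omega_{WP}$ is semipositive, and it is strictly positive wherever
the Kodaira-Spencer map is injective. So $\int_Z\omega_{WP}^{\dim Z} > 0$ for
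every positive dimensional subvariety $Z$. By the Nakai-Moishezon criterion
$\CH$ is ample. Hence there is a K\"ahler form $\omega_{WP} + d\beta$, with
$\beta$ a smooth one-form on $B$. Since $B$ is compact, both $\beta$ and the
primitive $\theta$ of Theorem \ref{thm:WP} are bounded on the universal cover.
So $B$ is K\"ahler hyperbolic. The assertion on $\chi(B,\Omega^p_B)$ is
Gromov's theorem \cite{gromov}, which states that these inequalities hold on
every compact K\"ahler hyperbolic manifold.
\end{proof}

\subsection{Amenable monodromy and the Arakelov inequality}

\begin{proof}[Proof of Corollary \ref{cor:arakelov}]
(1) Since $B$ is closed, Theorem \ref{thm:main} (2) gives a bounded primitive
$\theta$ of $\eta$ on $\widehat B$. Averaging the forms $h^*\theta$ for
$h \in \Gamma$ by an invariant mean, in the weak-$*$ sense, gives a
$\Gamma$-invariant one-form with $L^\infty$ coefficients. Its differential in
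the sense of currents is still $\eta$. It descends to $B$, and so
$\lambda = 0$.

(2) For $b \in B$, apply Theorem \ref{thm:main} (1) to the restriction of
$\exp_b$ to the disc of radius $R$, and integrate the resulting inequality over
$b \in B$. The Liouville measure on the unit tangent bundle is invariant under
the geodesic flow and under rotations. Therefore the area terms integrate to
$2\pi(\cosh R - 1)\int_B\eta$, and the length terms integrate to
$2\pi\sinh R \cdot N \cdot \operatorname{Area}(B)$. This gives
$$
\Big|\int_B\eta\Big| \leq \frac{\sinh R}{\cosh R - 1}\, N \cdot 2\pi(2g-2),
$$
and we let $R \to \infty$.
\end{proof}

\begin{rem}
For the family used above to prove sharpness, the phase norm is $n/4\pi$ times
the hyperbolic norm. With $N = n/4\pi$, the bound of Corollary
\ref{cor:arakelov} (2) is the classical Arakelov bound $n(g-1)$.
\end{rem}

\subsection{The graded symplectic mapping class group}

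Suppose that $b_1(M) = 0$ and $2c_1(M) = 0$ in $H^2(M;\Z)$. A trivialization of
the square of the canonical bundle defines a map $\det^2: \CL(TM) \to S^1$ on
the Lagrangian Grassmannian bundle of $M$. A \emph{graded symplectomorphism}
\cite{seidel:graded} is a pair $(\varphi,\alpha)$ with $\varphi \in \Symp(M)$
and $\alpha: \CL(TM) \to \R$ continuous, such that
$$
e^{2\pi i\alpha(\Lambda)} = {\det}^2(D\varphi\,\Lambda)/{\det}^2(\Lambda).
$$
The product is
$(\varphi,\alpha)(\psi,\beta) = (\varphi\psi,\,\alpha\circ D\psi + \beta)$. The
central elements $(\mathrm{id},m)$ with $m \in \Z$ are the \emph{shifts}.

\begin{cor}\label{cor:shift}
Let $G$ be a finitely generated subgroup of $\pi_0\Symp^{gr}(M)$, with a fixed
finite generating set. There is a constant $C$ such that a shift
$(\mathrm{id},m)$ lying in $G$ has word length at least $|m|/C$.
\end{cor}

\begin{proof}
Choose representatives of the generators and their inverses, and let $C>0$
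bound their functions $|\alpha|$. Suppose that a product $(\varphi,\alpha)$ of
$l$ of them is isotopic to $(\mathrm{id},m)$. Then $|\alpha| \leq Cl$. The
underlying isotopy from $\mathrm{id}$ to $\varphi$ is Hamiltonian, and we may
take its Hamiltonian to be one-periodic. The change of phase along this isotopy
is $\alpha - m$.

Let $x$ be a contractible one-periodic orbit, and let $\Lambda$ be a Lagrangian
plane at $x(0)$. The trivialization defining $\det^2$ extends over a disc
bounding $x$. So Lemma \ref{lem:mean} (3) gives
$$
m + \widehat\mu(x) = \lim_{k\to\infty}\frac1k\sum_{j=0}^{k-1}
\alpha(D\varphi^j\Lambda) \in [-Cl,\,Cl].
$$
Applying this to the orbits $x_\pm$ of Proposition \ref{prop:orbits}, we get
$|m| \leq Cl$.
\end{proof}

\section{Appendix: Phases of Lagrangian planes}

We prove Lemma \ref{lem:mean} (3). Let $\Psi(t) = U(t)P(t)$ be the polar
decomposition, with $U(t)$ unitary and $P(t)$ positive symmetric and
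symplectic. Write $\det U(t) = e^{\pi i r(t)}$ with $r$ continuous. The mean
index is the homogenization of this winding number, that is,
$\widehat\mu(\Psi) = \lim_{k \to \infty} r(k)/k$ (see \cite{BG,SZ}). Since
$$
{\det}^2(\Psi(t)\Lambda) = e^{2\pi i r(t)}\,{\det}^2(P(t)\Lambda),
$$
it is enough to show that a continuous argument of $\det^2(P(t)\Lambda)$ is
bounded.

After a unitary change of coordinates we may assume $\Lambda = \R^n$. We have
$\langle P(t)v,v\rangle > 0$ for $v \neq 0$, so $P(t)\R^n$ is transverse to
$i\R^n$. Hence $P(t)\R^n = (I + iA(t))\R^n$ for a continuous path $A(t)$ of
real symmetric matrices. If $a_1(t),\dots,a_n(t)$ are the eigenvalues of
$A(t)$, then $2\sum_j\arctan a_j(t)$ is a continuous argument of
$\det^2(P(t)\R^n)$. It lies in $(-n\pi,n\pi)$, which completes the proof.

\providecommand{\sig}{\sigma}
\end{document}
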